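\documentclass{amsart}

\usepackage{amsmath, amssymb}
\usepackage[colorlinks,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{mainthm}{Theorem}
\renewcommand{\themainthm}{\Alph{mainthm}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\NN}{\mathbb N}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\FF}{\mathbb F}
\newcommand{\PP}{\mathbb P}
\newcommand{\Gm}{\mathbb G_m}
\newcommand{\alg}{\mathrm{alg}}

\begin{document}

\title[Hilbert's tenth problem for hyperbolic varieties]{Hilbert's tenth problem for hyperbolic varieties\\ in positive characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}

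\subjclass[2020]{11U05, 14G05, 14G17, 11G10}

\begin{abstract}
Bell, Ghioca and Moosa gave an effective description of the rational points on a subvariety of a constant abelian variety in characteristic $p$. It is shown here that no such description exists for varieties that are finite over an abelian variety, even hyperbolic ones. Over every global function field, the existence of a rational point is undecidable for smooth projective varieties that have ample canonical bundle, are finite over an isotrivial abelian variety, and receive no nonconstant map from any abelian variety. The rational points of such a variety can project onto an arbitrary recursively enumerable part of a Frobenius orbit. By a separate argument, the isotrivial Mordell-Lang problem itself is shown to be undecidable when the group varies in an algebraic family.
\end{abstract}

\maketitle

\setcounter{tocdepth}{1}
\tableofcontents

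\section{Introduction}

\noindent
Call a projective scheme $X$ over a field $K$ {\em hyperbolic} if, over $K^{\alg}$, every morphism from an abelian variety to $X$ is constant. Such an $X$ contains no rational or elliptic curves, and a smooth curve is hyperbolic exactly when its genus is at least two. Lang's extension of the Mordell conjecture to higher dimensions~\cite{lang} predicts that a hyperbolic variety over a number field has finitely many rational points. For subvarieties of abelian varieties this is a theorem of Faltings~\cite{faltings}.

Over a function field of characteristic $p$ the Frobenius map can turn one rational point into infinitely many, so one has to ask for a description of $X(K)$ in place of its finiteness. For subvarieties of abelian varieties there is a good one. Hrushovski~\cite{hrushovski} traced the failure of Faltings' theorem to varieties defined over finite fields. Moosa and Scanlon~\cite{ms} showed that inside an abelian variety over a finite field, $X(K)$ is a finite union of translates of sums of Frobenius orbits and subgroups. Following work of Derksen~\cite{derksen}, Adamczewski and Bell~\cite{ab}, and Derksen and Masser~\cite{dm} on multiplicative groups, this description was made effective.

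\begin{theorem}[Bell-Ghioca-Moosa~\cite{bgm}]
\label{thm-bgm}
Let $G$ be an abelian variety over $\FF_q$, let $K$ be a function field over $\FF_q$, and let $X$ be a closed subvariety of $G_K$. Then one can compute a finite automaton recognising $X(K)$. In particular, one can decide whether $X(K)$ is empty and whether it is infinite.
\end{theorem}

How far does this extend? It cannot cover all varieties, as Hilbert's tenth problem has a negative answer over global function fields~\cite{pheidas, videla, shlapentokh, eisentrager}. But those proofs use unknowns that move freely along rational curves, and Poonen's reduction to smooth projective varieties~\cite{poonen} uses families of rational surfaces. So they leave room for an effective Mordell theorem for all hyperbolic varieties.

The first case beyond Theorem~\ref{thm-bgm} is that of varieties with a finite morphism to an abelian variety, and in characteristic zero these behave as expected. For function fields see Xie and Yuan~\cite{xy} and Gao~\cite{gao}. Over a number field, if such a variety is hyperbolic then all its subvarieties are of general type, by a theorem of Kawamata~\cite{kawamata}. Granting the effective form of Vojta's inequality in the recent preprint~\cite{openai}, its rational points can therefore be listed by induction on dimension, in the way that the Skolem problem is treated in~\cite{kravatskiy}.

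Our main theorem is that the opposite holds in characteristic $p$. By a {\em global function field} we mean the function field of a curve over a finite field. An abelian variety over it is {\em isotrivial} if, over an algebraic closure, it can be defined over a finite field.

\begin{mainthm}
\label{A}
Let $K$ be a global function field. There are an isotrivial abelian variety $G$ over $K$ and an integer $d$ for which no algorithm solves the following problem: given a smooth, projective, geometrically integral, hyperbolic $K$-variety $Y$ of dimension $d$, with ample canonical bundle and with a finite morphism $Y\to G$, decide whether $Y(K)$ is nonempty. The same is true of deciding whether $Y(K)$ is infinite.
\end{mainthm}

In particular, the height of the smallest rational point on a hyperbolic variety has no computable bound. The reason is that the structure theorem of Moosa and Scanlon has no analogue for these varieties.

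\begin{mainthm}
\label{B}
Let $K$ be a global function field of characteristic $p$. There are an isotrivial abelian variety $A$ over $K$, a point $P\in A(K)$ of infinite order, and a power $Q>1$ of $p$ with the following property. For every recursively enumerable $S\subseteq\NN$ there are a smooth, projective, geometrically integral, hyperbolic $K$-variety $Y$, with ample canonical bundle and finite over an isotrivial abelian variety, and a morphism $\pi:Y\to A$ such that
$$\pi\big(Y(K)\big)=\{Q^aP:a\in S\}.$$
After replacing $K$ by a finite separable extension independent of $S$, one can take both abelian varieties to be defined over the constant field of $K$, with $A$ an elliptic curve whose Frobenius endomorphism is multiplication by $Q$.
\end{mainthm}

Here is how the proof goes. On a suitable supersingular elliptic curve $E$ the Frobenius is an integer $Q$, and a finite cover of $E\times E$ detects the pairs $(W,Q^aW)$. To keep a variety built from such covers hyperbolic, we cannot let any unknown move freely in $E$. So we use only unknowns that are determined, up to finite ambiguity, by Frobenius exponents, such as the solution $W$ of $(pQ^a-1)W=(Q^b-1)P$. That $W$ is rational is a divisibility condition on powers of $p$. In Section~\ref{sect-div} we show that conditions of this kind define every recursively enumerable set of exponents. The cover is constructed in Section~\ref{sect-cover}, a singular hyperbolic scheme in Section~\ref{sect-scheme}, and the smooth variety in Section~\ref{sect-smooth}.

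One can also stay with subvarieties and ask whether the algorithms of~\cite{dm, bgm} can be run on a whole algebraic family of groups at once. They cannot, already for tori.

\begin{mainthm}
\label{C}
Fix a prime $p$. For $s=(s_1,\dots,s_r)\in(\FF_p^{\alg})^r$ let
$$\gamma_s:=(t,\,t+1,\,t+s_1,\dots,t+s_r)\in\Gm^{r+2}\big(\FF_p^{\alg}(t)\big)$$
and $\Gamma_s:=\langle\gamma_s\rangle\times\langle\gamma_s\rangle\times\langle\gamma_s\rangle$. There is no algorithm which, given $r$ and a closed subscheme $X\subseteq\Gm^{3r+6}$ over $\FF_p$, decides whether $X\cap\Gamma_s\neq\emptyset$ for some $s$.
\end{mainthm}

This is proved in Section~\ref{sect-families}, which is independent of the rest. It comes from the undecidability of polynomial equations over $\FF_p^{\alg}$ involving two unknown powers of Frobenius. For a single large power of Frobenius, by contrast, Hrushovski~\cite{frobenius} showed that the whole asymptotic first-order theory is decidable.

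Several ingredients have predecessors. The use of Frobenius orbits to prove undecidability goes back to Denef~\cite{denef} and Pheidas~\cite{pheidas}, and endomorphisms of elliptic curves are used for this purpose in~\cite{pheidas-ell}. Lemma~\ref{link} is a variant, proved here in full, of the definitions of Frobenius orbits by Pasten, Pheidas and Vidaux~\cite{ppv} and Pasten~\cite{pasten}; see~\cite{pv} for recent work on diophantine sets over these fields. Addition and divisibility alone have a decidable existential theory~\cite{beltyukov, lipshitz}, and the idea of recovering multiplication from them and a relation of polynomial growth is Kosovskii's~\cite{kosovskii}. Lemma~\ref{radical} adapts the olympiad problem which says that $2^n-1$ divides a number of the form $x^2+9$ only when $n$ is a power of $2$. Section~\ref{sect-smooth} combines a Bertini argument in the style of~\cite{ka} with the device, familiar from Poonen's work, of fibring over a base with very few rational points.

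The dimension $d$ that we obtain is large. We say nothing about hyperbolic surfaces, or about varieties with ample cotangent bundle, for which see~\cite{gr}. None of the results in characteristic zero mentioned above is used in the proofs. Throughout, $\NN$ contains $0$.

\bigskip
\section{Divisibility among polynomials in powers of $p$}
\label{sect-div}

\noindent
Fix a prime $p$, and an integer $m\geq4$ having a prime factor $\mu$ that does not divide $p(p-1)$.

\begin{definition}
\label{def-adm}
A {\em basic condition} on $(n_1,\dots,n_r)\in\NN^r$ is one of the form
\begin{itemize}
\item[(i)] $f(p^{n_1},\dots,p^{n_r})=0$, or
\item[(ii)] $m\nmid n_j$ and $(p^{n_j}-1)^\delta$ divides $f(p^{n_1},\dots,p^{n_r})$,
\end{itemize}
where $f\in\ZZ[X_1,\dots,X_r]$, the index $j$, and the integer $\delta\geq1$ are fixed. A relation on $\NN$ is {\em admissible} if it is a coordinate projection of the set defined by a finite conjunction of basic conditions.
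\end{definition}

The requirement $m\nmid n_j$ is what will make our varieties hyperbolic. The aim of this section is:

\begin{proposition}
\label{re-adm}
Every recursively enumerable subset of $\NN$ is admissible.
\end{proposition}

Admissible relations are closed under conjunction and existential quantification. A linear equation in the $n_i$ with integer coefficients is an equality of two monomials in $p,p^{n_1},\dots,p^{n_r}$, so it is admissible. Hence so are linear inequalities. We may also substitute an affine-linear form with integer coefficients for a variable, with the understanding that its value is required to be nonnegative. Finally, the relation
\begin{equation}
\label{divides}
m\nmid b\ \text{ and }\ b\mid c
\end{equation}
is admissible, since $b\mid c$ if and only if $p^b-1\mid p^c-1$.

The next lemma gives control over all the prime factors of an exponent. Let $h\in\ZZ[X]$ be the cyclotomic polynomial of order $p^2$, and let $D(a,b)$ be the relation
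$$a\geq1,\quad m\nmid b,\quad\text{and}\quad p^b-1\ \text{ divides }\ (p^a-1)h(k)\ \text{ for some }k\in\NN.$$

\begin{lemma}
\label{radical}
The relation $D$ is admissible. Moreover:
\begin{itemize}
\item[(a)] if $D(a,b)$ holds then every prime factor of $b$ divides $a$;
\item[(b)] if $a$ is a positive multiple of $p$, and $b=p^ja$ with $j\geq0$, and $m\nmid b$, then $D(a,b)$ holds.
\end{itemize}
\end{lemma}

\begin{proof}
If $c=kb$ then
$$\frac{p^c-1}{p^b-1}=\sum_{i<k}p^{ib}\equiv k\pmod{p^b-1}.$$
Let $\delta=\deg h$ and $h^*(X,Y)=Y^\delta h(X/Y)$. It follows that $D(a,b)$ holds if and only if $a\geq1$ and there is a $c$ satisfying~\eqref{divides} such that $(p^b-1)^{\delta+1}$ divides $(p^a-1)\,h^*(p^c-1,p^b-1)$. So $D$ is admissible.

For~(a), suppose a prime $\ell$ divides $b$ but not $a$. Then $p^\ell-1$ divides $(p^a-1)h(k)$, and $\gcd(p^\ell-1,p^a-1)=p-1$. So $N:=(p^\ell-1)/(p-1)$ divides $h(k)$. If $\lambda$ is a prime factor of $N$ then $\lambda\neq p$, so $k$ has order $p^2$ modulo $\lambda$, and therefore $\lambda\equiv1\pmod{p^2}$. Hence $N\equiv1\pmod{p^2}$. But $N=1+p+\cdots+p^{\ell-1}\equiv1+p\pmod{p^2}$, a contradiction.

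For~(b), we need a root of $h$ modulo $N:=(p^b-1)/(p^a-1)$. Let $\lambda$ be a prime factor of $N$, so that $\lambda\neq p$. As $N\equiv p^j\pmod{p^a-1}$, the prime $\lambda$ does not divide $p^a-1$. The order of $p$ modulo $\lambda$ thus divides $p^ja$ but not $a$. Since $p\mid a$, this order is divisible by $p^2$. So $\lambda\equiv1\pmod{p^2}$, and $h$ has a simple root modulo $\lambda$. Hensel's lemma and the Chinese remainder theorem give a root modulo $N$.
\end{proof}

No power of $p$ is divisible by $m$. So, for $u\geq2$, the relation $D(p,u)$ says precisely that $u$ is a power of $p$. A second use of $D$ now produces quadratic growth.

\begin{lemma}
\label{growth}
There is an admissible relation $R(x,y)$ such that, for all $x\geq1$,
$$y\leq x^2\ \implies\ R(x,y)\ \implies\ y\leq p^{10}x^2.$$
\end{lemma}

\begin{proof}
Let $R(x,y)$ say that there are powers $u<v$ of $p$ with
$$x<u\leq p^2x,\qquad y\leq v,\qquad D\big(p(u-1),\,v-u\big).$$

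Suppose $y\leq x^2$. The interval $(x,p^2x]$ contains two consecutive powers of $p$. As $\mu\nmid p-1$, one of them, say $u$, has $\mu\nmid u-1$. Take $v=u^2$. Then $v-u=u(u-1)$ is not divisible by $\mu$, hence not by $m$, and it is $p(u-1)$ times a power of $p$. So $R(x,y)$ holds by Lemma~\ref{radical}(b).

Suppose $R(x,y)$ holds, with $u=p^i$ and $v=p^{i+j}$. By Lemma~\ref{radical}(a), every prime factor of $p^j-1$ divides $p^i-1$. If $j>6$ then Zsigmondy's theorem~\cite{zsigmondy} provides a prime modulo which $p$ has order exactly $j$, and so $j\mid i$. In every case $j\leq i+6$, whence $y\leq v\leq p^6u^2\leq p^{10}x^2$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{re-adm}]
Let $x_0:=p^{10}$. We claim that, for $x\geq x_0$,
\begin{equation}
\label{square}
y=x^2\iff R(x,y)\ \text{ and }\ (mx+c)\mid(m^2y-c^2)\ \text{ for }c=1,2,3.
\end{equation}
The forward implication is clear. Conversely, the divisibilities say that $m^2(y-x^2)$ is a multiple of $mx+1$, $mx+2$ and $mx+3$. The least common multiple of three consecutive integers is at least half their product, so here it exceeds $(mx)^3/2$. On the other hand, Lemma~\ref{growth} gives
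$$m^2|y-x^2|\leq m^2p^{10}x^2<(mx)^3/2.$$
Hence $y=x^2$.

As $m\geq4$, none of the $mx+c$ is divisible by $m$. So the right side of~\eqref{square} is admissible, by~\eqref{divides}. Substituting $(x+x_0,\ y+2x_0x+x_0^2)$ for $(x,y)$ shows that the graph of squaring on all of $\NN$ is admissible. Hence so is the graph of multiplication, and so is every diophantine set. By the Davis-Putnam-Robinson-Matiyasevich theorem~\cite{mat}, every recursively enumerable subset of $\NN$ is diophantine.
\end{proof}

\bigskip
\section{A finite cover recognising Frobenius}
\label{sect-cover}

\noindent
Let $k=\FF_q$ with $q>2$. For each $c\in\PP^1(k)$ fix a nonzero linear form $\lambda_c$ over $k$ vanishing at $c$. For $c,c'\in\PP^1(k)$ consider the form
$$\Theta_{c,c'}(w,w'):=\lambda_c(w')\,\lambda_{c'}(w)\,\big(\lambda_c(w)\,\lambda_{c'}(w')\big)^{q-2},$$
which has bidegree $(q-1,q-1)$ on $\PP^1\times\PP^1$.

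\begin{definition}
Let $L$ be a field containing $k$. Two points $w,w'\in\PP^1(L)$ are {\em linked} if every $\Theta_{c,c'}(w,w')$ is a $(q-1)$st power in $L$, possibly zero.
\end{definition}

This does not depend on the choice of homogeneous coordinates. It is symmetric because $\Theta_{c,c'}(w',w)=\Theta_{c',c}(w,w')$. Also, $w$ and $w^{q^e}$ are linked for all $e\geq0$, since $\lambda_c(w^{q^e})=\lambda_c(w)^{q^e}$ and $q^e\equiv1\pmod{q-1}$. Here is a converse.

\begin{lemma}
\label{link}
Let $L$ be the function field of a smooth projective curve of genus $g$ over an algebraically closed field containing $k$, and suppose $q\geq6g+9$. If $w,w'\in\PP^1(L)$ are linked and not both constant, then $w'=w^{q^e}$ or $w=(w')^{q^e}$ for some $e\geq0$.
\end{lemma}

\begin{proof}
View $w$ and $w'$ as maps from the curve to $\PP^1$. By symmetry we may assume that $w$ is nonconstant, of separable degree $d$, and that $w'$ is either constant or of separable degree at most $d$. Write $w=u^{p^i}$ with $u$ separable of degree $d$. Let $\Sigma$ be $\PP^1(k)$, with the value of $w'$ removed if $w'$ is constant. So $|\Sigma|\geq q$.

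For a point $z$ of the curve and $c\in\Sigma$, let $\nu_c(w,z)$ be the multiplicity of $z$ in the fibre of $w$ over $c$, and similarly for $w'$. Choose $c'\in\PP^1(k)$ different from $w(z)$ and $w'(z)$. Then $\Theta_{c,c'}(w,w')$ is nonzero, and computing its order at $z$ gives
\begin{equation}
\label{cong}
\nu_c(w',z)\equiv\nu_c(w,z)\pmod{q-1}.
\end{equation}

Let $Z_1$ be the set of points $z$ at which $u$ is unramified and $w(z)\in\Sigma$. By Riemann-Hurwitz, the ramification indices of $u$ satisfy $\sum(e_z-1)\leq2g-2+2d$, so those that exceed $1$ sum to at most $2(2g-2+2d)$. Hence
$$|Z_1|\geq(q-4)d-4g+4>0.$$
If $z\in Z_1$ and $c=w(z)$ then $\nu_c(w,z)=p^i$, which is nonzero modulo $q-1$. So $w'(z)=c$ by~\eqref{cong}. By the definition of $\Sigma$, this shows that $w'$ is not constant.

Write $w'=(u')^{p^j}$ with $u'$ separable, and let $Z_2$ be the set of points of $Z_1$ at which $u'$ is unramified. Then
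$$|Z_2|\geq|Z_1|-(2g-2+2d)\geq(q-6)d-6g+6>2d.$$
At a point of $Z_2$, the congruence~\eqref{cong} reads $p^j\equiv p^i\pmod{q-1}$. So $p^{j-i}=q^e$ for some $e\in\ZZ$. For every $z\in Z_2$ we have $u(z)^{p^i}=u'(z)^{p^j}\in\PP^1(k)$, and therefore $u(z)=u'(z)$. Two distinct maps to $\PP^1$ of degree at most $d$ agree at no more than $2d$ points. So $u=u'$, and the lemma follows.
\end{proof}

\begin{corollary}
\label{cover}
Let $E$ be an elliptic curve over $k$ whose $q$-power Frobenius is multiplication by an integer $Q\geq4$. There is a finite $k$-morphism $\Psi\to E\times E$ with the following properties.
\begin{itemize}
\item[(a)] For every field $L\supseteq k$, every $W\in E(L)$, and every $e\geq0$, the pair $(W,Q^eW)$ lifts to $\Psi(L)$.
\item[(b)] Let $L$ and $q$ be as in Lemma~\ref{link}. If $(W,W')\in E(L)^2$ lifts to $\Psi(L)$, then either $W$ and $W'$ are both constant, or both are nonconstant and $W'=Q^eW$ or $W=Q^eW'$ for some $e\geq0$.
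\end{itemize}
\end{corollary}

\begin{proof}
The equations $z_{c,c'}^{\,q-1}=\Theta_{c,c'}$ define a closed subscheme $\Phi$ of the total space of $\mathcal O(1,1)^{\oplus(q+1)^2}$. It is finite over $\PP^1\times\PP^1$, and the pairs that lift to $\Phi(L)$ are the linked ones. Let $x:E\to\PP^1$ be the quotient by $\pm1$. As $|E(k)|=(Q-1)^2>4$, there is $\tau\in E(k)$ with $2\tau\neq0$. Let $\Psi$ be the fibre product over $E\times E$ of the pullbacks of $\Phi$ along
$$(W,W')\mapsto\big(x(W),x(W')\big)\quad\text{and}\quad(W,W')\mapsto\big(x(W+\tau),x(W'+\tau)\big).$$
Since $x(QW)=x(W)^q$ and $Q\tau=\tau$, we have~(a).

For~(b), suppose $W$ and $W'$ are not both constant. By Lemma~\ref{link}, after interchanging them if necessary, $W'=\epsilon Q^eW$ with $\epsilon=\pm1$ and $e\geq0$. In particular both are nonconstant. A relation of the same kind holds between $W+\tau$ and $W'+\tau$. As $E(L)$ modulo its constant points is torsion-free, that relation must be $W'+\tau=\epsilon Q^e(W+\tau)$. Subtracting gives $\tau=\epsilon\tau$, so $\epsilon=1$.
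\end{proof}

\bigskip
\section{A hyperbolic scheme attached to a recursively enumerable set}
\label{sect-scheme}

\noindent
We begin by enlarging the ground field.

\begin{lemma}
\label{setup}
Every global function field of characteristic $p$ has a finite separable extension $K$, of genus $g$ say, with the following properties.
\begin{enumerate}
\item The constant field of $K$ is $k=\FF_q$, where $q=Q^2\geq6g+15$ and $Q=p^m$, with $m$ as in Section~\ref{sect-div}.
\item There is an elliptic curve $E$ over $k$ whose $q$-power Frobenius is multiplication by $Q$.
\item There are $P,P'\in E(K)$ whose classes are part of a basis of the free abelian group $M:=E(K)/E(k)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Take a supersingular elliptic curve $E$ over $\FF_{p^2}$. Some power of its Frobenius is an integer, so its $p^{2m}$-power Frobenius is multiplication by $p^m$ for all sufficiently divisible $m$. After a finite separable extension, our field contains $\FF_{p^2}$ and the coordinates of a nonconstant point of $E$. A further extension of constants, which does not change the genus, gives~(1) and~(2). The group $M$ is nonzero and torsion-free, and it is finitely generated by the Mordell-Weil theorem. All endomorphisms of $E$ commute with $Q$, and so are defined over $k$. Thus $M\otimes\QQ$ is a vector space over a quaternion division algebra, and $M$ has rank at least four.
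\end{proof}

For the rest of this section fix $K,E,P,P'$ as in the lemma, and $\Psi$ as in Corollary~\ref{cover}.

\begin{proposition}
\label{singular}
For every recursively enumerable $S\subseteq\NN$ there is a finite $K$-morphism $X\to E^n$, for some $n$, such that $X$ is hyperbolic and the first coordinate $\pi:X\to E$ satisfies $\pi(X(K))=\{Q^aP:a\in S\}$. Moreover, every nonempty fibre of $X(K)\to E(K)$ is infinite.
\end{proposition}

\medskip
\subsection{Programs}
A {\em program} in the exponents $a=(a_1,\dots,a_r)\in\NN^r$ is a list of rules defining rational numbers $w_0=1,w_1,\dots,w_s$, together with a subset $I\subseteq\{1,\dots,s\}$. The rule for $w_i$ has one of the forms
\begin{itemize}
\item[(R1)] $w_i=\sum_{h<i}c_hw_h$, with $c_h\in\ZZ$;
\item[(R2)] $w_i=Q^{a_j}w_h$, with $h<i$;
\item[(R3)] $w_i=w_h/(p^\rho Q^{a_j}-1)$, with $h<i$ and $0<\rho<m$.
\end{itemize}
The program {\em accepts} $a$ if all the $w_i$ are integers and $w_i=0$ for $i\in I$.

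\begin{lemma}
\label{programs}
If $S\subseteq\NN$ is recursively enumerable, then there are finitely many programs such that $S$ is the set of first coordinates of the tuples accepted by at least one of them.
\end{lemma}

\begin{proof}
By Proposition~\ref{re-adm}, $\{ma:a\in S\}$ is the set of first coordinates of the solutions $(n_1,\dots,n_r)$ of a conjunction of basic conditions. Write $n_j=ma_j+\rho_j$ with $0\leq\rho_j<m$. In a solution we have $\rho_1=0$, and $\rho_j\neq0$ whenever $j$ is the index in a condition of type~(ii). Fix one of the finitely many vectors $(\rho_j)$ with these properties. Each number $f(p^{n_1},\dots,p^{n_r})$ that occurs is then an integer polynomial in the $Q^{a_j}$, and can be computed by~(R1) and~(R2). For a condition of type~(i), put the index of the result in $I$. For one of type~(ii), divide the result $\delta$ times by $p^{\rho_j}Q^{a_j}-1$ using~(R3). This program accepts $a$ exactly when the corresponding $(n_1,\dots,n_r)$ is a solution.
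\end{proof}

\medskip
\subsection{The scheme of a program}
Given a program, introduce unknown points of $E$ as follows: $T_j$ and $T_j'$ for $1\leq j\leq r$; $W_i$ for $1\leq i\leq s$; and $W_i'$ for each $i$ governed by~(R3). Regard them as the coordinates on $E^n$, with $T_1$ first, and put $W_0:=P$. Write $W\sim W'$ for the requirement that $(W,W')$ lift to $\Psi$. Write $W\to_jW'$ for the three requirements
$$W\sim W',\qquad W+P\sim W'+T_j,\qquad W+P'\sim W'+T_j'.$$
We impose
\begin{equation}
\label{exponent}
P\sim T_j,\qquad P'\sim T_j',\qquad P+P'\sim T_j+T_j'\qquad(1\leq j\leq r),
\end{equation}
the equations $W_i=0$ for $i\in I$, and, according to the rule for $w_i$,
\begin{itemize}
\item[(G1)] $W_i=\sum_{h<i}c_hW_h$;
\item[(G2)] $W_h\to_jW_i$;
\item[(G3)] $W_i\to_jW_i'$ and $p^\rho W_i'-W_i=W_h$.
\end{itemize}
The equations define a closed subscheme of $E^n_K$. Each requirement $\sim$ gives a morphism from this subscheme to $E\times E$, along which we pull back $\Psi$. The fibre product of these pullbacks is the {\em scheme of the program}, denoted by $X$. It is finite over $E^n$. For any field $L\supseteq K$, the image of $X(L)$ in $E(L)^n$ is the set of tuples that satisfy all the equations and requirements over $L$.

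\begin{lemma}
\label{points}
The image of $X(K)$ under $(T_1,\dots,T_r)$ is the set of all tuples $(Q^{a_1}P,\dots,Q^{a_r}P)$ such that the program accepts $a$.
\end{lemma}

\begin{proof}
If $a$ is accepted, take $T_j=Q^{a_j}P$, $T_j'=Q^{a_j}P'$, $W_i=w_iP$, and in~(G3) take $W_i'=Q^{a_j}W_i$. The equations hold. Every pair that is required to lift has the form $(W,Q^{a_j}W)$, so Corollary~\ref{cover}(a) applies.

Conversely, take a point of $X(K)$. We apply Corollary~\ref{cover}(b) with $L=Kk^{\alg}$, and write $\overline W$ for the class in $M$ of $W\in E(K)$. None of $\overline P$, $\overline{P'}$, $\overline P+\overline{P'}$ lies in $QM$. So~\eqref{exponent} gives
$$T_j=Q^{a_j}P,\qquad T_j'=Q^{b_j}P',\qquad T_j+T_j'=Q^{c_j}(P+P')$$
with $a_j,b_j,c_j\in\NN$. The independence of $\overline P$ and $\overline{P'}$ forces $a_j=b_j=c_j$.

We claim that $W\to_jW'$ implies $\overline{W'}=Q^{a_j}\overline W$. If $\overline W=0$ then $\overline{W'}=0$, because $W\sim W'$. Otherwise $\overline{W'}=Q^e\overline W$ in $M\otimes\QQ$ for some $e\in\ZZ$, and $\overline W$ is linearly independent from at least one of $\overline P$ and $\overline{P'}$. Say it is independent from $\overline P$; the other case is the same. From $W+P\sim W'+T_j$ we get
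$$Q^e\overline W+Q^{a_j}\overline P=Q^{e'}(\overline W+\overline P)$$
for some $e'\in\ZZ$. Hence $e=e'=a_j$, which proves the claim.

It now follows by induction on $i$ that $\overline{W_i}=w_i\overline P$ in $M\otimes\QQ$, where the $w_i$ are computed from $a$ by the program. As $\overline P$ belongs to a basis of $M$, each $w_i$ is an integer, and $w_i=0$ for $i\in I$. So $a$ is accepted.
\end{proof}

\begin{lemma}
\label{hyperbolic}
The scheme $X$ is hyperbolic.
\end{lemma}

\begin{proof}
Suppose $B\to X$ is a nonconstant morphism from an abelian variety over $K^{\alg}$. As $X$ is finite over $E^n$, some coordinate $B\to E$ is nonconstant, and so is a translate of a nonzero homomorphism. By Poincar\'e reducibility it is nonconstant on some elliptic curve in $B$. So we may assume that $B$ is an elliptic curve.

Let $L=K^{\alg}(B)$. Since $q\geq15$, Corollary~\ref{cover}(b) applies to $L$, whose constant field is $K^{\alg}$. In particular $P$ and $P'$ are now constant. We show that all the coordinates of our $L$-point of $X$ are constant, which is a contradiction.

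The $T_j$ and $T_j'$ are constant by~\eqref{exponent}. Suppose that $W_0,\dots,W_{i-1}$ are constant. In case~(G1) so is $W_i$. The same holds in case~(G2), as $W_h\sim W_i$. In case~(G3) we have $W_i\sim W_i'$. If these two points are not both constant, then their classes in $\big(E(L)/E(K^{\alg})\big)\otimes\QQ$ are $\xi$ and $Q^e\xi$, for some $\xi\neq0$ and $e\in\ZZ$. As $p^\rho W_i'-W_i=W_h$ is constant, we get $p^\rho Q^e=1$. This is impossible, because $Q=p^m$ and $0<\rho<m$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{singular}]
Take the programs given by Lemma~\ref{programs}, and add to each a further exponent that occurs in none of its rules. Append zero coordinates so that their schemes are all finite over the same $E^n$, and let $X$ be the disjoint union. Lemmas~\ref{points} and~\ref{hyperbolic} give the first assertion. The unused exponent gives the second.
\end{proof}

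\begin{remark}
A point of $X(K)$ is determined up to bounded ambiguity by its exponents, and its height is at least a constant times $q^{\max a_j}$, up to a bounded error. So $X(K)$ has $O((\log H)^r)$ points of height at most $H$. For subvarieties of abelian varieties over finite fields, the gap theorem of~\cite[\S8]{bgm} says that such sparse growth occurs only when $X(K)$ is a finite union of translates of sums of Frobenius orbits. For finite morphisms, even the image of $X(K)$ in $E(K)$ need not be a recursive set.
\end{remark}

\bigskip
\section{Passing to smooth varieties}
\label{sect-smooth}

\noindent
A resolution of the scheme just constructed could contain rational curves. Instead of resolving it, we make it a fibre of a smooth variety whose other fibres are finite and have no rational points. In this section $K$ is any global function field.

\begin{lemma}
\label{onepoint}
There is a smooth, projective, geometrically integral curve $C$ of genus at least two over the constant field of $K$ such that $C(K)$ is a single point.
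\end{lemma}

\begin{proof}
Let $\FF_{q_0}$ be the constant field, and let $C$ be the smooth projective model of
$$y^{q_0}-y=1+x(x^{q_0}-x)^\nu.$$
The right side has degree prime to $p$. So $C$ is geometrically integral, has a single point at infinity, and has genus $(q_0-1)q_0\nu/2$. There are no affine $\FF_{q_0}$-points. For large $\nu$ the genus exceeds that of $K$, so there are no nonconstant $K$-points either.
\end{proof}

Fix such a curve $C$, and embed it in its Jacobian $J$.

\begin{proposition}
\label{smoothing}
Let $A_0$ be an abelian variety over $K$, and let $Z=A_0\times\PP^e$ have dimension $N\geq1$. Let $H$ be a very ample line bundle on $Z$, and let $s\geq3N$ be such that $\omega_Z\otimes H^s$ is ample. Suppose that the common zero locus $X$ of $f_1,\dots,f_s\in H^0(Z,H)$ is hyperbolic and finite over $A_0$.

Put $B:=C^{s+N}$, and let $o$ be its only $K$-point. Then from the $f_i$ one can compute a smooth, geometrically integral, hyperbolic closed subvariety $Y\subseteq Z\times B$ of dimension $2N$, with ample canonical bundle and finite over $A_0\times B$, such that $Y(K)=X(K)\times\{o\}$.
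\end{proposition}

\begin{proof}
Let $n:=s+N=\dim B$. Let $\mathcal L$ be the square of a very ample line bundle on $B$, let $V\subseteq H^0(B,\mathcal L)$ be the space of sections vanishing at $o$, and fix a section $\eta\notin V$. Then $V$ maps onto $\mathcal L\otimes\mathfrak m_o/\mathfrak m_o^2$, and (after extending scalars) onto the first-order jets of $\mathcal L$ at every geometric point $b\neq o$. For $g=(g_1,\dots,g_s)$ with $g_i\in H^0(Z,H)\otimes V$, put
$$\sigma_i:=f_i\otimes\eta+g_i\in H^0(Z\times B,H\boxtimes\mathcal L),\qquad Y_j:=\{\sigma_1=\cdots=\sigma_j=0\},$$
and let $Y:=Y_s$. The fibre of $Y$ over $o$ is $X$. We claim that for general $g$:
\begin{itemize}
\item[(a)] each $Y_j$ is smooth of codimension $j$;
\item[(b)] the fibre of $Y$ over every geometric point $b\neq o$ is finite.
\end{itemize}
We count dimensions over $K^{\alg}$.

At a point $(z,b)$ with $b\neq o$, the first-order jets of $\sigma_1,\dots,\sigma_j$ depend on $g$ through a surjective affine map. The $g$ for which these sections vanish at $(z,b)$ with dependent differentials therefore form a set of codimension
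$$j+(N+n-j+1)>\dim(Z\times B).$$
At a point $(z,o)$, the $j\times n$ matrix of derivatives along $B$ also depends on $g$ through a surjective affine map. It has rank less than $j$ in codimension $n-j+1>\dim Z$. This proves~(a).

For~(b), let $\Delta\subseteq H^0(Z,H)^s$ be the set of tuples $(h_1,\dots,h_s)$ with infinitely many common zeros. For such a tuple there is a chain $Z=Z_0\supseteq Z_1\supseteq\cdots\supseteq Z_s$ in which $Z_i$ is a positive-dimensional irreducible component of $\{h_1=\cdots=h_i=0\}$. At most $N-1$ of the inclusions are strict. So for at least $s-N+1$ indices $i$, the section $h_i$ vanishes on a positive-dimensional component of $\{h_1=\cdots=h_{i-1}=0\}$. Given $h_1,\dots,h_{i-1}$, this confines $h_i$ to finitely many subspaces of codimension at least two, because $H$ is very ample. Hence
$$\operatorname{codim}\Delta\geq2(s-N+1)>s+N=\dim B.$$
For $b\neq o$, the map $g\mapsto(\sigma_i|_{Z\times\{b\}})_i$ is affine and surjective onto $H^0(Z,H)^s$. So a general $g$ avoids $\Delta$ for all $b\neq o$, which proves~(b).

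As $K$ is infinite, some $g$ defined over $K$ satisfies~(a) and~(b). Both conditions can be tested by elimination theory, so such a $g$ can be found by search.

Each $Y_j$ is a smooth ample divisor in $Y_{j-1}$, which has dimension at least two. By~\cite[III.7.9]{hartshorne} and induction, $Y$ is geometrically connected, and hence geometrically integral. Its dimension is $N+n-s=2N$. Its canonical bundle is the restriction of the ample bundle $(\omega_Z\otimes H^s)\boxtimes(\omega_B\otimes\mathcal L^s)$. The map $Y\to A_0\times B$ is proper, and it has finite fibres by~(b) and the hypothesis on $X$. So it is finite.

The curve $C$ is hyperbolic, so a morphism from an abelian variety to $Y$ lands in a single fibre over $B$. That fibre is either finite or $X$, so the morphism is constant. Finally, $Y(K)=X(K)\times\{o\}$ because $B(K)=\{o\}$.
\end{proof}

We can now prove the first two theorems.

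\begin{proof}[Proof of Theorem~\ref{B}]
Let $K'/K$ be an extension given by Lemma~\ref{setup}, with its $E$, $P$ and $Q$. Let $X'\to E^n$ be given by Proposition~\ref{singular} over $K'$. Let $A$ and $X$ be the Weil restrictions to $K$ of $E_{K'}$ and $X'$. As $K'/K$ is separable, these become over $K^{\alg}$ the products of the conjugates of $E$ and of $X'$, respectively. Hence $A$ is an isotrivial abelian variety, $X$ is hyperbolic, and $X\to A^n$ is finite. Moreover $A(K)=E(K')$ and $X(K)=X'(K')$.

Embed $X$ over $A^n$ as a closed subscheme of $Z=A^n\times\PP^e$, and let $\pi:Z\to A$ be the first projection. For suitable $H$ and $s$, Proposition~\ref{smoothing} gives a variety $Y$ that is finite over the isotrivial abelian variety $A^n\times J^{s+N}$. It has all the required properties, since
$$\pi(Y(K))=\pi(X(K))=\{Q^aP:a\in S\}.$$
The last assertion of the theorem is the case $K=K'$.
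\end{proof}

\begin{proof}[Proof of Theorem~\ref{A}]
Fix a recursively enumerable set $S\subseteq\NN$ that is not recursive, and let $X\subseteq Z$ and $\pi$ be as in the previous proof. For $a\in\NN$ put
$$X_a:=X\cap\pi^{-1}(Q^aP).$$
This scheme is hyperbolic and finite over $A^n$. By Proposition~\ref{singular}, $X_a(K)$ is infinite if $a\in S$ and empty otherwise.

Let $H=H_1\otimes\pi^*H_2$, where $H_2$ is very ample on $A$, and $H_1$ is very ample on $Z$ with $X$ cut out by sections of $H_1$. From $a$ we can compute sections of $H$ that cut out $X_a$. Choose $s\geq\max\{3N,\dim H^0(Z,H)\}$ with $\omega_Z\otimes H^s$ ample. Taking a basis for the span of our sections and padding with zeros, we may assume that there are exactly $s$ of them.

Proposition~\ref{smoothing} now computes from $a$ a variety $Y_a$ of the kind described in the theorem, with $d=2N$ and $G=A^n\times J^{s+N}$ independent of $a$. The set $Y_a(K)$ is infinite if $a\in S$ and empty otherwise. An algorithm for either problem would therefore decide membership in $S$.
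\end{proof}

\bigskip
\section{Isotrivial Mordell-Lang in families}
\label{sect-families}

\noindent
Theorem~\ref{C} rests on the following statement about finite fields. Powers of tuples are taken coordinatewise.

\begin{proposition}
\label{twofrob}
There is no algorithm which, given $r$ and a closed subscheme $V\subseteq\mathbb A^{3r}$ over $\FF_p$, decides whether $(s,s^{p^b},s^{p^c})\in V$ for some $s\in(\FF_p^{\alg})^r$ and $b,c\in\NN$.
\end{proposition}

The idea is to code a rational function by its residue at a point $\alpha$, and to test an identity between such functions at a second point $\beta$. The test is valid when $\beta$ has degree at least that of $\alpha$. Since we cannot require this, we also run the test with $\alpha$ and $\beta$ interchanged.

\begin{proof}
By Pheidas~\cite{pheidas} for odd $p$ and Videla~\cite{videla} for $p=2$, it is undecidable whether a polynomial equation with coefficients in $\FF_p[x]$ has a solution in $\FF_p(x)$. Homogenise such an equation and multiply by a power of the new variable $Y_0$. We get $f\in\FF_p[x][Y_0,\dots,Y_n]$, homogeneous of some degree $\delta$ in the $Y_i$ and of degree at most $\delta$ in $x$. The undecidable question is then whether
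\begin{equation}
\label{h10}
f(x;U_0,\dots,U_n)=0\quad\text{for some }U_0,\dots,U_n\in\FF_p[x]\text{ with }U_0\neq0.
\end{equation}

Write $\tau(z)=z^{p^b}$ and $\rho(z)=z^{p^c}$. We construct from $f$ a system of polynomial equations and inequations over $\FF_p$, in finitely many unknowns from $\FF_p^{\alg}$ and their images under $\tau$ and $\rho$, that is solvable for some $b,c$ if and only if~\eqref{h10} holds. This suffices, since an inequation can be replaced by an equation in one more unknown.

First take an unknown $\theta$ with $\theta^p=\theta+1$ and $\rho(\theta)\neq\theta$. As $\rho(\theta)=\theta+c$, this says that $p\nmid c$. All the unknowns below are required to be fixed by $\rho$, so they lie in $\FF_{p^c}$. Take unknowns $\alpha,\beta$ with
$$\tau(\alpha)=\alpha^p,\qquad\tau(\beta)=\beta,\qquad\alpha\neq\beta.$$
Let $\mathcal S(\tau,\alpha,\beta)$ be the following system in further unknowns $u_i,v_{ij},y_{ij}$, for $0\leq i\leq n$ and $0\leq j\leq\delta$:
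\begin{gather}
\tau(u_i)=u_i^p,\qquad\tau(v_{ij})=v_{ij},\qquad\frac{u_i}{(\beta-\alpha)^{j+1}}-v_{ij}=\tau(y_{ij})-y_{ij},\label{average}\\
v_{00}\neq0,\qquad f\big(\beta+\varepsilon;\,v_0(\varepsilon),\dots,v_n(\varepsilon)\big)\equiv0\pmod{\varepsilon^{\delta+1}}.\label{jet}
\end{gather}
Here $\varepsilon$ is an indeterminate and $v_i(\varepsilon):=\sum_jv_{ij}(-\varepsilon)^j$.

The automorphism $\tau'(z):=\tau^{-1}(z^p)$ fixes $\alpha$ and sends $\beta$ to $\beta^p$. It can be used in our equations, because $z'=\tau'(z)$ is equivalent to $\tau(z')=z^p$. The full system consists of the conditions on $\theta,\alpha,\beta$, together with $\mathcal S(\tau,\alpha,\beta)$ and a copy of $\mathcal S(\tau',\beta,\alpha)$ in new unknowns.

Suppose the system has a solution. By symmetry we may assume that the degrees over $\FF_p$ satisfy $\deg\alpha\leq\deg\beta$. Put
\begin{equation}
\label{residues}
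R_i(x):=\frac1c\sum_{h=0}^{c-1}\frac{u_i^{p^h}}{x-\alpha^{p^h}}.
\end{equation}
This function lies in $\FF_p(x)$ and vanishes at infinity. Its poles are simple and are conjugates of $\alpha$. So $R_i=U_i/m_\alpha$, where $m_\alpha$ is the minimal polynomial of $\alpha$ and $U_i\in\FF_p[x]$ has degree less than $\deg\alpha$. Note that $\beta-\alpha^{p^h}=\tau^h(\beta-\alpha)\neq0$.

As $\tau^c$ is the identity on $\FF_{p^c}$, applying $\frac1c\sum_{h<c}\tau^h$ to the last equation of~\eqref{average} gives
\begin{equation}
\label{values}
v_{ij}=\frac1c\sum_{h=0}^{c-1}\frac{u_i^{p^h}}{(\beta-\alpha^{p^h})^{j+1}}.
\end{equation}
That is, $R_i(\beta+\varepsilon)\equiv v_i(\varepsilon)$ modulo $\varepsilon^{\delta+1}$. By~\eqref{jet} we have $U_0\neq0$, and the polynomial $f(x;U_0,\dots,U_n)\in\FF_p[x]$ vanishes to order at least $\delta+1$ at $\beta$, hence at each conjugate of $\beta$. But its degree is at most
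$$\delta+\delta(\deg\alpha-1)<(\delta+1)\deg\beta.$$
So it is zero, and~\eqref{h10} holds.

Conversely, let $U_0,\dots,U_n$ satisfy~\eqref{h10}. Choose distinct primes $\ell_1,\ell_2$ that exceed $p$ and the degrees of all the $U_i$. Let $c=\ell_1\ell_2$, and let $b$ be congruent to $1$ modulo $\ell_1$ and to $0$ modulo $\ell_2$. Take $\alpha$ and $\beta$ of degrees $\ell_1$ and $\ell_2$, and put $u_i:=\ell_1U_i(\alpha)/m_\alpha'(\alpha)$. By partial fractions, the function~\eqref{residues} is then $U_i/m_\alpha$.

Define the $v_{ij}$ by~\eqref{values}. They satisfy~\eqref{jet}, where $v_{00}\neq0$ because $\deg U_0<\deg\beta$. Also $v_{ij}$ is the average of $u_i/(\beta-\alpha)^{j+1}$ under the group generated by $\tau$, whose order on $\FF_{p^c}$ is prime to $p$. So $v_{ij}$ is fixed by $\tau$, and the $y_{ij}$ exist by the additive form of Hilbert's Theorem~90. This solves $\mathcal S(\tau,\alpha,\beta)$, and $\mathcal S(\tau',\beta,\alpha)$ is solved in the same way.
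\end{proof}

\begin{proof}[Proof of Theorem~\ref{C}]
Write the points of $\Gm^{r+2}$ as $\xi=(\xi_0,\xi_1,\dots,\xi_{r+1})$. Let $\Lambda$ be the subvariety $\xi_1=\xi_0+1$, and define $\phi:\Lambda\to\mathbb A^r$ by
$$\phi(\xi)=(\xi_2-\xi_0,\dots,\xi_{r+1}-\xi_0).$$
Given $V\subseteq\mathbb A^{3r}$, let $X\subseteq\Lambda^3$ be its preimage under $\phi\times\phi\times\phi$.

For $n\in\ZZ$ we have $(t+1)^n=t^n+1$ if and only if $n=p^e$ for some $e\in\NN$. So these are the $n$ for which $\gamma_s^n\in\Lambda$, and then $\phi(\gamma_s^n)=s^{p^e}$. Thus $X$ meets $\Gamma_s$ if and only if
$$(s^{p^{e_0}},s^{p^{e_1}},s^{p^{e_2}})\in V\quad\text{for some }e_0,e_1,e_2\in\NN.$$
Since Frobenius has finite order on $\FF_p(s)$, such a triple has the form $(\tilde s,\tilde s^{p^b},\tilde s^{p^c})$ with $\tilde s=s^{p^{e_0}}$ and $b,c\in\NN$. Hence $X$ meets some $\Gamma_s$ if and only if $V$ has a point of the form considered in Proposition~\ref{twofrob}, and that is undecidable.
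\end{proof}

\bigskip
\end{document}
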